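\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,enumitem}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}

\def\lra{\longrightarrow}
\def\lr#1{\langle#1\rangle}
\def\Si{\Sigma}
\def\Om{\Omega}
\def\C{\mathbb C}
\def\F{\mathbb F}
\def\bP{\mathbb P}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\cE{\mathcal E}
\def\cQ{\mathcal Q}
\def\cS{\mathcal S}
\def\mm{/\!\!/}
\def\Ext{\textnormal{Ext}}
\def\tExt{\widehat{\textnormal{Ext}}{}}
\def\GL{\textnormal{GL}}
\def\Spec{\textnormal{Spec}\,}
\def\Sq{\textnormal{Sq}}
\def\St{\textnormal{St}}
\def\Sym{\textnormal{Sym}}

\begin{document}

\title{The Exponent of Torsion in String Bordism\\ and in Its Higher Analogues}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We show that every torsion element of the string bordism ring has order dividing~$24$.
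The bound is attained in dimension three.
It is the string counterpart of the theorems of Wall and of Anderson, Brown, and Peterson
that all torsion in oriented and spin bordism has order two.
The odd-primary part of the statement was known; we prove the $2$-primary part.
We also show that the pattern ends with string structures.
For every $k\ge9$ and every odd prime~$p$, the bordism ring $\pi_*MO\lr{k}$ contains
$p$-torsion of arbitrarily large order.
The same holds at all primes for $\pi_*MU\lr{k}$ with $k\ge7$.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{intro_sec}

\subsection{Background and Motivation}
\label{backgr_subs}

\noindent
Let $BO\lr{k}$ and $BU\lr{k}$ be the $(k\!-\!1)$-connected covers of $BO$ and $BU$,
and let $MO\lr{k}$ and $MU\lr{k}$ be their Thom spectra.
For $k=1,2,4,8$, the ring $\pi_*MO\lr{k}$ is the unoriented, oriented, spin, and
string bordism ring, respectively.
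The additive structure of the first three was determined in \cite{Th}, \cite{Wa}, and~\cite{ABP}.
In each of them, every nonzero torsion element has order two.\\

\noindent
String bordism is far less well understood.
Its low-dimensional groups were found in~\cite{Gi2}; the third one is~$\Z/24$.
There is no $p$-torsion for $p\ge5$; see \cite{Gi1} and~\cite{HR}.
Hovey and Ravenel prove in~\cite{HR} that all $3$-torsion is annihilated by~$3$.
At the prime~$2$, there are computations in a range of dimensions, such as~\cite{GM},
and partial splittings after $K(2)$-localization, such as~\cite{LS}.
To our knowledge, it has not been known whether the orders of the $2$-torsion elements
are bounded at all.\\

\noindent
The method of~\cite{HR} is to smash the Thom spectrum with a finite complex with even cells
so that it becomes a wedge of Brown-Peterson spectra.
This bounds the $p$-torsion for those spectra $MO\lr{k}$ and $MU\lr{k}$
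whose mod~$p$ homology lies in even degrees, in particular for $MU\lr6$ at all primes.
It cannot apply in the presence of odd-degree homology.
It thus leaves open the question of bounded torsion for $MO\lr8$ at the prime~$2$
and for the more highly connected covers.
In this paper we find the optimal bound in the first case.
In the second case we show that there is no bound,
with the one exception noted in Remark~2 below.

\subsection{Main Theorems}
\label{mainthm_subs}

\begin{thm}
\label{string_thm}
The torsion subgroup of the string bordism ring $\pi_*MO\lr8$ is annihilated by~$24$.
\end{thm}

\noindent
Rational string bordism is detected by Pontryagin numbers.
Theorem~\ref{string_thm} thus says that if all Pontryagin numbers of a closed string manifold
vanish, then the disjoint union of $24$ copies of it is a string boundary.
Since $\pi_3MO\lr8=\Z/24$, no smaller number has this property.

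\begin{thm}
\label{unbounded_thm}
Let $p$ be a prime. Suppose either $R=MO\lr{k}$ with $k\ge9$ and $p$ odd,
or $R=MU\lr{k}$ with $k\ge7$.
Then $\pi_*R$ contains an element of order $p^r$ for every $r\ge1$.
\end{thm}

\noindent
The table below lists the exponent of the $p$-torsion subgroup of $\pi_*MO\lr{k}$.
The entries marked with an asterisk are obtained in this paper.

\begin{center}
\begin{tabular}{l|c|c|c}
\hline
structure & $p=2$ & $p=3$ & $p\ge5$\\
\hline
unoriented, oriented, spin ($k=1,2,4$) & $2$ & $1$ & $1$\\
string ($k=8$) & $8^*$ & $3$ & $1$\\
fivebrane and higher ($k\ge9$) & ? & $\infty^*$ & $\infty^*$\\
\hline
\end{tabular}
\end{center}

\noindent
{\it Remark 1:} Along with~\cite{HR}, Theorem~\ref{unbounded_thm} completely answers
the question in the complex case:
for each prime~$p$, the $p$-torsion of $\pi_*MU\lr{k}$ is bounded if and only if $k\le6$.\\

\noindent
{\it Remark 2:} We do not decide whether the $2$-torsion of $\pi_*MO\lr{k}$ is bounded for $k\ge9$.
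The proof of Theorem~\ref{unbounded_thm} uses the Thom isomorphism in $p$-local complex bordism,
which we have for real bundles only if $p$ is odd.

\subsection{Outline of the Proofs}
\label{outline_subs}

\noindent
From now on, all spectra are localized at a prime~$p$.
Homology and cohomology are taken with coefficients in~$\F_p$ unless indicated otherwise,
and $A$ is the mod~$p$ Steenrod algebra.
We call a graded group {\tt even} if it vanishes in all odd degrees.
It has {\tt bounded torsion} if a single power of~$p$ annihilates all of its torsion elements.\\

\noindent
For $p=2$, let $A(2)\subset A$ be the subalgebra generated by $\Sq^1$, $\Sq^2$, and $\Sq^4$.
Denote by $E(2)\subset A(2)$ the exterior algebra on the Milnor primitives $Q_0$, $Q_1$, and~$Q_2$.
For a sub-Hopf algebra $B$ of a Hopf algebra $B'$, we write $B'\mm B=B'\otimes_B\F_2$.
There is a finite $2$-local spectrum~$Y$, usually called $DA(1)$,
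with cells in dimensions $0,2,4,6,6,8,10,12$, such that
\begin{equation}\label{Ycoh_e}
H^*Y\approx A(2)\mm E(2)
\end{equation}
as an $A(2)$-module; see Section~4 in~\cite{Mt}.
Let $\iota\!:S^0\lra Y$ be the inclusion of the bottom cell.

\begin{lmm}
\label{split_lmm}
At the prime~$2$, there is a splitting $MO\lr8\wedge Y\simeq Z\vee H$ such that
$\pi_*Z$ is even and torsion-free and $H$ is a wedge of suspensions of~$H\F_2$.
\end{lmm}

\begin{lmm}
\label{trace_lmm}
At the prime~$2$, there is a map $\tau\!:Y\lra MO\lr8$ such that $\tau\circ\iota$
is $8$ times the unit. It induces the zero homomorphism in mod~$2$ cohomology.
\end{lmm}

\noindent
These two lemmas imply Theorem~\ref{string_thm} as follows.
By the odd-primary results quoted in Subsection~\ref{backgr_subs}, it is enough to
show that the torsion of the $2$-local ring $\pi_*MO\lr8$ is annihilated by~$8$.
With $\mu$ denoting the multiplication on $MO\lr8$, let
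$$\bar\tau=\mu\circ(1\wedge\tau)\!: MO\lr8\wedge Y\lra MO\lr8.$$
This map is zero in cohomology, and $\bar\tau\circ(1\wedge\iota)$ is multiplication by~$8$.
By a theorem of Margolis, recalled as~\ref{maps_item} in Subsection~\ref{facts_subs},
the restriction of $\bar\tau$ to the summand $H$ is null.
If $x\in\pi_*MO\lr8$ is a torsion element, then the component of $(1\wedge\iota)_*x$ in
the torsion-free group $\pi_*Z$ vanishes. Thus,
$$8x=\bar\tau_*(1\wedge\iota)_*x=0.$$

\noindent
The proof of Lemma~\ref{split_lmm} consists of showing that
\begin{enumerate}[label=(S\arabic*)]
\item every nonzero linear combination of $Q_0,Q_1,Q_2$ maps the even indecomposables of
$H^*BO\lr8$ onto the odd ones;
\item as a consequence, the Tate cohomology of $H^*BO\lr8$ over $E(2)$ is even and
$v_0$-torsion-free in all nonnegative filtrations;
\item the Adams $E_2$-term of $MO\lr8\wedge Y$ is a retract of $\Ext_{E(2)}(H^*BO\lr8,\F_2)$.
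\end{enumerate}
The first step rests on Stong's computation of $H^*BO\lr8$ in~\cite{St} and
the last one on a theorem of Bahri and Mahowald~\cite{BM}.
The plan of smashing with a small complex and then returning along a map of small degree
follows the $3$-primary argument of~\cite{HR}.
Splittings into a torsion-free part and an Eilenberg-MacLane part are familiar from
the work of Adams on $ku\wedge ku$ in Part~III of~\cite{Ad} and of Culver on
$BP\lr2\wedge BP\lr2$ in~\cite{Cu}.
The map~$\tau$ is modeled on the degree-$8$ transfer from $TMF_1(3)\simeq TMF\wedge Y$ to $TMF$,
but we construct it by obstruction theory.\\

\noindent
Theorem~\ref{unbounded_thm} also follows from two lemmas, valid at every prime.
Let $BP\lr{i}$ denote the truncated Brown-Peterson spectra of~\cite{JW}.

\begin{lmm}
\label{compare_lmm}
Let $R=MO\lr{k}$ or $R=MU\lr{k}$.
If $\pi_*R$ has bounded torsion, then so does $MU_*R$.
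\end{lmm}

\begin{lmm}
\label{ghost_lmm}
If $d\ge2p+3$, then $MU_*\big(\Om^{\infty}\Si^dBP\lr1\big)$ does not have bounded torsion.
\end{lmm}

\noindent
Suppose $R$ is as in Theorem~\ref{unbounded_thm}, and $X$ is the corresponding space
$BO\lr{k}$ or $BU\lr{k}$.
If $p$ is odd, $H^*(MSO;\Z_{(p)})$ is even and free, and so oriented bundles have Thom classes
in $p$-local complex cobordism. In all cases under consideration we thus have $MU_*R\approx MU_*X$.
We next use the Adams splittings
$$ku\simeq\bigvee_{i=0}^{p-2}\Si^{2i}BP\lr1 \qquad\hbox{and}\qquad
ko\simeq\!\!\bigvee_{i=0}^{(p-3)/2}\!\!\Si^{4i}BP\lr1\quad(p\hbox{ odd}).$$
In the complex case, $X$ is $p$-locally $\Om^{\infty}\Si^{2m}ku$ with $m\ge4$.
In the real case, it is $p$-locally $\Om^{\infty}\Si^{4m}ko$ with $m\ge3$.
Therefore, $\Om^{\infty}\Si^dBP\lr1$ is a retract of $X_{(p)}$, with
$$d=2m+2p-4\ge 2p+4 \qquad\hbox{or}\qquad d=4m+2p-6\ge 2p+6,$$
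respectively. By Lemma~\ref{ghost_lmm}, $MU_*R$ does not have bounded torsion.
By Lemma~\ref{compare_lmm}, neither does~$\pi_*R$. This proves Theorem~\ref{unbounded_thm}.\\

\noindent
For Lemma~\ref{compare_lmm}, we view $R$ as a module over a Thom spectrum $T$ whose base is
one of Wilson's spaces with even homology~\cite{W1}.
Such Thom spectra were applied to $MO\lr{k}$ and $MU\lr{k}$ by Hovey~\cite{Ho},
and the finite-complex method of~\cite{HR} works for them.
For Lemma~\ref{ghost_lmm}, we observe that bounded torsion in the Morava $E$-homology of a space
forces each rationally trivial $E$-cohomology class to have a power which is torsion.
We then exhibit a class that has no such power.
It extends the $BP$ fundamental class of an Eilenberg-MacLane space studied in \cite{Ta} and~\cite{RWY}.

\section{Algebraic Observations}
\label{alg_sec}

\subsection{On Tate Cohomology over Exterior Algebras}
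\label{tate_subs}

\noindent
Let $\F$ be a field of characteristic~$2$ and $\cE$ the exterior Hopf algebra on
a finite-dimensional, positively graded space $\cQ$ of primitive elements.
Choose a complete resolution $\mathcal P_{\bullet}$ of $\F$ by finitely generated free graded
$\cE$-modules. For a graded $\cE$-module~$M$, let $\tExt_{\cE}^{s,t}(M)$ be the dual of
the degree-$t$ part of $H_s(\mathcal P_{\bullet}\otimes_{\cE}M)$.
We use the following standard properties of these groups.
\begin{enumerate}[label=(T\arabic*)]
\item\label{low_item} If $s>0$, then $\tExt_{\cE}^{s,t}(M)=\Ext_{\cE}^{s,t}(M,\F)$.
The group $\tExt_{\cE}^{0,t}(M)$ consists of the homomorphisms $M\lra\Si^t\F$
modulo those that lift to~$\Si^t\cE$.
\item\label{trunc_item} Short exact sequences of modules induce long exact sequences.
For fixed $s$ and~$t$, there is an integer $D$ such that $\tExt_{\cE}^{s,t}(M)$ does not change
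when $M$ is divided by a submodule concentrated in degrees above~$D$.
\item\label{hyper_item} Suppose $v\in\cQ^*=\Ext^1_{\cE}(\F,\F)$ is a nonzero element of internal
degree~$1$ and $\cE'$ is the exterior algebra on~$\ker v$. There is an exact sequence
\begin{equation}\label{hyper_e}
\tExt_{\cE'}^{s,t+1}(M)\lra \tExt_{\cE}^{s,t}(M)\stackrel{v}{\lra}
\tExt_{\cE}^{s+1,t+1}(M)\lra \tExt_{\cE'}^{s+1,t+1}(M).
\end{equation}
\end{enumerate}
The last sequence is induced by $0\lra\Si M\lra\cE\otimes_{\cE'}M\lra M\lra0$.
The next lemma is an instance of the correspondence of~\cite{BGG}; we give a direct proof.

\begin{lmm}
\label{pencil_lmm}
Suppose $\F$ is algebraically closed, $\cQ\neq0$ is concentrated in degree~$1$, and
$K=\bigoplus_{b\ge0}K^b$ is a finite-dimensional graded $\cE$-module.
If the complex $(K,Q)$ is exact at $K^b$ for all $b>0$ and all nonzero $Q\in\cQ$, then
$$\tExt_{\cE}^{s,s+b}(K)=0 \qquad\forall~s\ge0,~b\neq0.$$
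\end{lmm}

\noindent
{\it Proof:} The $s$th term of a minimal free resolution of $K$ is generated in degrees at least~$s$.
Along with~\ref{low_item}, this gives the claim for $b<0$.\\

\noindent
For $b>0$, we prove the vanishing for all $s\in\Z$ by induction on $\dim\cQ$.
If $\cQ$ is spanned by one element~$Q$, the group in question is dual to the homology of $(K,Q)$ at~$K^b$
and so is zero. Suppose $\dim\cQ\ge2$.
The hypothesis of the lemma passes to each hyperplane in~$\cQ$.
By the inductive assumption and~\eqref{hyper_e},
$$v\!:\tExt_{\cE}^{s,s+b}(K)\lra\tExt_{\cE}^{s+1,s+1+b}(K)$$
is an isomorphism for {\it every} nonzero $v\in\cQ^*$.
If these two finite-dimensional spaces were nonzero, the determinant of this map would be a
homogeneous polynomial of positive degree on $\cQ^*$ vanishing only at the origin.
This is impossible, since $\dim\cQ^*\ge2$ and $\F$ is algebraically closed.

\subsection{Milnor Operations on $BO\lr8$}
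\label{milnor_subs}

\noindent
In this subsection $p=2$. Let $\alpha(i)$ be the sum of the binary digits of~$i$.
By~\cite{St}, the homomorphism $H^*BO\lra H^*BO\lr8$ is surjective, and
\begin{equation}\label{stong_e}
M\equiv H^*BO\lr8=\F_2\big[w_n\!:\alpha(n\!-\!1)\ge3\big].
\end{equation}
Let $v_0\in\Ext^{1,1}_{E(2)}(\F_2,\F_2)$ be the class dual to~$Q_0$.

\begin{prp}
\label{tate_prp}
If $s\ge0$, then $\tExt_{E(2)}^{s,t}(M)=0$ whenever $t-s$ is odd, and
$$v_0\!:\tExt_{E(2)}^{s,t}(M)\lra\tExt_{E(2)}^{s+1,t+1}(M)$$
is injective for all~$t$.
\end{prp}

\noindent
{\it Proof:} Let $\cE$ be either $E(2)$ or the exterior algebra on $Q_1$ and~$Q_2$.
We will show that
\begin{equation}\label{even_e}
\tExt_{\cE}^{s,t}(M)=0 \qquad\hbox{if}\quad s\ge0\quad\hbox{and}\quad t-s~\hbox{is odd}.
\end{equation}
This includes the first claim. It also implies the second: if $t-s$ is odd, the domain of $v_0$ vanishes,
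and if $t-s$ is even, the first term in~\eqref{hyper_e} vanishes.\\

\noindent
Let $I\subset M$ be the augmentation ideal and $N=I/I^2$.
By~\eqref{stong_e}, the even and odd parts of $N$ have bases
$$x_c=w_{2c+2}\quad\hbox{with}~\alpha(c)\ge2 \qquad\hbox{and}\qquad
y_i=w_{2i+1}\quad\hbox{with}~\alpha(i)\ge3,$$
respectively. If $\alpha(i)\le2$, the image $y_i$ of $w_{2i+1}$ in $N$ is zero.
By the Wu formula, $\Sq^rw_{j+1}$ equals $\binom{j}{r}w_{j+r+1}$ modulo decomposables.
Thus, $A$ acts on the classes $w_{j+1}$ modulo decomposables as it does on the powers $a^j$
of a class of degree one. Since $Q_ka^j=j\,a^{j+2^{k+1}-1}$,
\begin{equation}\label{Qaction_e}
Q_kx_c=y_{c+2^k}\quad\hbox{and}\quad Q_ky_i=0 \qquad\hbox{in}~N.
\end{equation}

\noindent
Let $\F$ be an algebraic closure of $\F_2$ and
$Q=\lambda_0Q_0+\lambda_1Q_1+\lambda_2Q_2$ a nonzero $\F$-linear combination. We claim that
\begin{equation}\label{onto_e}
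Q\!:N^{\textnormal{even}}\otimes\F\lra N^{\textnormal{odd}}\otimes\F \quad\hbox{is surjective}.
\end{equation}
Let $k$ be the largest index with $\lambda_k\neq0$.
If $\alpha(i)\ge3$, then $i\ge7>2^k$ and $\alpha(i\!-\!2^k)\ge\alpha(i)\!-\!1\ge2$.
By~\eqref{Qaction_e}, $Qx_{i-2^k}$ is $\lambda_ky_i$ plus a combination of the classes $y_j$ with $j<i$.
The claim follows by induction on~$i$.\\

\noindent
Fix $s\ge0$ and $t$ with $t-s$ odd, and choose $D$ as in~\ref{trunc_item}.
The operations $Q_k$ are derivations. They preserve the powers of~$I$, and
$I^j/I^{j+1}=\Sym^jN$ as $\cE$-modules.
Let $\bar N$ be the quotient of $N$ by its part of degree above~$D$.
By~\ref{trunc_item}, it is enough to verify that
\begin{equation}\label{even_e2}
\tExt_{\cE}^{s,t}\big(\Sym^j\bar N\big)=0 \qquad\forall~j\ge0.
\end{equation}
We extend the scalars to $\F$ and give $K=\Sym^j\bar N\otimes\F$ a second grading,
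called {\tt weight}, by the number of factors~$y_i$ in a monomial.
Each $Q_k$ has weight one. On both $K$ and~$\cE$, the weight and the original degree have the same parity.\\

\noindent
Let $Q$ be a nonzero linear combination of the generators of~$\cE$.
Property~\eqref{onto_e} passes to the finite-dimensional quotient~$\bar N$.
After a change of bases in the even and odd parts of $\bar N\otimes\F$, the complex
$(\Sym^*\bar N\otimes\F,Q)$ is thus a tensor product of complexes of two kinds:
$$\F[x]\quad\hbox{with}~Qx=0 \qquad\hbox{and}\qquad \F[x,y]\quad\hbox{with}~Qx=y,~Qy=0,$$
where $x$ has weight zero and $y$ has weight one.
Their homologies are $\F[x]$ and $\F[x^2]$, which lie in weight zero.
Therefore, Lemma~\ref{pencil_lmm} applies to $K$ graded by weight.
It shows that $\tExt^s_{\cE}(K)$ is concentrated in weight~$s$, and so in original degrees congruent to $s$
modulo~$2$. This gives~\eqref{even_e2}.

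\subsection{Some Properties of Comodule Algebras}
\label{comod_subs}

\noindent
This subsection is used only for Lemma~\ref{compare_lmm}; the prime $p$ is arbitrary.
Let
$$P=\F_p[\xi_1,\xi_2,\ldots], \qquad \deg\xi_i=2(p^i\!-\!1),$$
be the Hopf subalgebra of the dual Steenrod algebra $A_*$ dual to $A/(Q_0)$.
For $p=2$, these $\xi_i$ are the squares of Milnor's generators.
The points of the group scheme $\Spec P$ in an $\F_p$-algebra $C$ are the series
\begin{equation}\label{series_e}
g(x)=x+\sum_{i\ge1}\xi_ix^{p^i}, \qquad \xi_i\in C,
\end{equation}
under composition.
All comodules below are graded left comodules, bounded below and of finite type.\\

\noindent
Let $B\subset P$ be a graded subalgebra with $\Delta(B)\subset P\otimes B$ and $B^+$
its augmentation ideal. Then $\bar P=P/B^+P$ is a quotient Hopf algebra of~$P$.
If $L$ is a $B$-module in the category of $P$-comodules, then $\bar L=L/B^+L$ is a $\bar P$-comodule.
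The following is a version of the Milnor-Moore argument~\cite{MM}.

\begin{lmm}
\label{cofree_lmm}
If $\bar L$ is a cofree $\bar P$-comodule, then $L$ is a cofree $P$-comodule.
\end{lmm}

\noindent
{\it Proof:} For any $L$ as above, the coaction followed by the projection gives a map
$\phi\!:L\lra P\otimes\bar L$. It is a homomorphism of $P$-comodules and of $B$-modules.
Choose a graded linear section $\sigma$ of $L\lra\bar L$.
Then $\phi(\sigma(z))$ is $1\otimes z$ plus terms whose second factor has lower degree than~$z$.
Thus, the composition
$$B\otimes\bar L\lra L\stackrel{\phi}{\lra}P\otimes\bar L, \qquad b\otimes z\lra\phi\big(b\,\sigma(z)\big),$$
is injective. The first map is surjective by the graded Nakayama lemma.
It follows that $L\approx B\otimes\bar L$ and that $\phi$ is injective.
In particular, $P\approx B\otimes\bar P$.\\

\noindent
The image of $\phi$ lies in the cotensor product $P\,\square_{\bar P}\bar L$.
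If $\bar L=\bar P\otimes W$, this cotensor product is $P\otimes W$.
It has the same dimension as $L\approx B\otimes\bar P\otimes W$ in each degree, and so $L\approx P\otimes W$.

\begin{lmm}
\label{finite_lmm}
Let $m\ge2$ and let $\bar P$ be a graded quotient Hopf algebra of~$P$.
Suppose the series~\eqref{series_e} with coefficients in $\bar P$ satisfies
\begin{equation}\label{cube_e}
\prod_{\emptyset\neq S\subset\{1,\ldots,m\}}\!\!\!\bigg(\frac{g(x_S)}{x_S}\bigg)^{(-1)^{|S|}}=1,
\qquad\hbox{where}\quad x_S=\sum_{i\in S}x_i.
\end{equation}
Then $\bar P$ is generated by $\xi_1,\ldots,\xi_{m-1}$ and is finite-dimensional.
\end{lmm}

\noindent
{\it Proof:} Since $g'(x)=1$, the logarithmic derivative of $g(x)/x$ is
$$\frac1{g(x)}-\frac1x\equiv\sum_{j\ge0}f_jx^j.$$
Taking the logarithmic derivative of~\eqref{cube_e} with respect to $x_1$, we find that
$$f_j\sum_{S\ni1}(-1)^{|S|}x_S^j=0 \qquad\forall~j\ge0.$$
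Up to sign, the sum consists of the terms of $(x_1\!+\!\ldots\!+\!x_m)^j$ divisible by $x_2\cdots x_m$.
By Lucas's theorem, it is nonzero over $\F_p$ if the sum of the base-$p$ digits of $j$ is at least $m\!-\!1$.
The digit sum of $p^i\!-\!2$ is $i(p\!-\!1)\!-\!1$, and so $f_{p^i-2}=0$ for all $i\ge m$.
On the other hand, $f_{p^i-2}+\xi_i$ is a polynomial in $\xi_1,\ldots,\xi_{i-1}$ without constant term.
This gives the first claim. It also shows that a point of $\Spec\bar P$ with
$\xi_1=\ldots=\xi_{m-1}=0$ is the identity.\\

\noindent
Suppose $g$ is a nontrivial point of the group scheme $\Spec\bar P$ in a field.
Additive series over this field form a ring under addition and composition.
It has characteristic~$p$ and no zero divisors.
In this ring, $g^{p^r}=1+(g-1)^{p^r}$.
Thus, $g^{p^r}$ is a nontrivial point of $\Spec\bar P$ with $\xi_i=0$ for all $i<p^r$.
For $p^r\ge m$ this is impossible.
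Therefore, the generators $\xi_1,\ldots,\xi_{m-1}$ of $\bar P$ are nilpotent.

\section{Homotopy Computations}
\label{homotopy_sec}

\subsection{Results Used from the Literature}
\label{facts_subs}

\noindent
Besides \eqref{Ycoh_e} and~\eqref{stong_e}, Lemmas~\ref{split_lmm} and~\ref{trace_lmm} rely on
the following $2$-primary statements. In the first two, $X$ is a bounded below spectrum of finite type.
\begin{enumerate}[label=(F\arabic*)]
\item\label{split_item} There is a splitting $X\simeq Z\vee H$ such that $H$ is a wedge of suspensions
of $H\F_2$ and the $A$-module $H^*Z$ has no free summand~\cite{Ma}.
\item\label{maps_item} A map from a suspension of $H\F_2$ to $X$ which is zero in cohomology is null~\cite{Ma}.
\item\label{BM_item} The homomorphism $A\mm A(2)\lra H^*MO\lr8$ sending $1$ to the Thom class $U$
is a split injection of $A$-modules~\cite{BM}.
\item\label{groups_item} The groups $\pi_iMO\lr8$ vanish for $i=5,7,11$.
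The kernel of multiplication by $\eta$ on $\pi_9MO\lr8$ is $\{0,\nu^3\}$.
\end{enumerate}
The groups in~\ref{groups_item} are computed in~\cite{Gi2}.
In this range the ring $\pi_*MO\lr8$ agrees with $\pi_*tmf$; see~\cite{Hi}.
The group $\pi_9\approx(\Z/2)^2$ is generated by $\nu^3$ and $\eta c_4$,
and $\eta\nu^3=0$, while $\eta^2c_4\neq0$; see~\cite{BR}.\\

\noindent
Lemmas~\ref{compare_lmm} and~\ref{ghost_lmm} rely on the following statements, valid at all primes.
\begin{enumerate}[label=(F\arabic*),start=5]
\item\label{wilson1_item} For $m\ge1$, the integral homology of $\Om^{\infty}\Si^{2m}MU$ is even, free,
and of finite type~\cite{W1}.
\item\label{wilson2_item} If $0<N\le2(1\!+\!p\!+\!\ldots\!+\!p^i)$, the map
$\Om^{\infty}\Si^NBP\lra\Om^{\infty}\Si^NBP\lr{i}$ has a section up to homotopy~\cite{W2}.
\item\label{delta_item} With $BP\lr{-1}=H\F_p$, there are cofiber sequences
$$\Si^{2p^i-2}BP\lr{i}\stackrel{v_i}{\lra}BP\lr{i}\lra BP\lr{i\!-\!1}
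\stackrel{\delta_i}{\lra}\Si^{2p^i-1}BP\lr{i}, \qquad i\ge0.$$
The mod~$p$ reduction of $\delta_iz$ is a fixed nonzero multiple of $Q_i$ applied to the mod~$p$
reduction of~$z$; see \cite{JW} and~\cite{W2}.
\item\label{BV_item} If $V=(\Z/p)^n$, then
$BP^*(BV)=BP^*[[x_1,\ldots,x_n]]/([p](x_1),\ldots,[p](x_n))$; see~\cite{La1}.
The same formula holds for the Morava $E$-theories.
\item\label{morava_item} Morava $E$-theory $E$ of height $n$ is an $E_{\infty}$-ring~\cite{GH}.
It is even and $2$-periodic, receives a ring map from $BP$, and $E_0$ is a complete regular local ring
of dimension~$n$ and characteristic zero. For every spectrum~$X$, $E_*X=E_*\otimes_{MU_*}MU_*X$, and
the functor $E_*\otimes_{MU_*}(-)$ is exact on $MU_*MU$-comodules~\cite{La2}.
\end{enumerate}

\subsection{Proof of Lemma~\ref{split_lmm}}
\label{split_subs}

\noindent
In this subsection and the next one, $p=2$ and $R=MO\lr8$.
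Let $\rho\!:H^*R\lra A\mm A(2)$ be a retraction provided by~\ref{BM_item} and
$\varepsilon\!:A\mm A(2)\lra\F_2$ the augmentation.
Since $\varepsilon\circ\rho$ is induced by the unit of~$R$, the composition
$$H^*R\stackrel{\mu^*}{\lra}H^*R\otimes H^*R\stackrel{\rho\otimes1}{\lra}
A\mm A(2)\otimes H^*R\stackrel{\varepsilon\otimes1}{\lra}H^*R$$
is the identity. Thus, the $A$-module $H^*(R\wedge Y)$ is a retract of
\begin{equation}\label{shear_e}
A\mm A(2)\otimes H^*Y\otimes H^*R\approx
A\otimes_{A(2)}\big(A(2)\mm E(2)\otimes H^*R\big)\approx A\otimes_{E(2)}H^*R.
\end{equation}
Here we have used~\eqref{Ycoh_e} and, twice, the isomorphism
$B'\mm B\otimes L\approx B'\otimes_BL$ for a $B'$-module~$L$.
As $BO\lr8$ is $7$-connected, $Q_0$, $Q_1$, and $Q_2$ annihilate~$U$.
The Thom isomorphism therefore identifies $H^*R$ with the module $M$ of~\eqref{stong_e} over~$E(2)$.\\

\noindent
Write $R\wedge Y\simeq Z\vee H$ as in~\ref{split_item}.
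By~\eqref{shear_e}, there are homomorphisms of $A$-modules
$$H^*Z\stackrel{j}{\lra}A\otimes_{E(2)}M\stackrel{r}{\lra}H^*Z \qquad\hbox{with}\quad r\circ j=1.$$
By change of rings, the Adams $E_2$-term $E_2^{s,t}=\Ext_A^{s,t}(H^*Z,\F_2)$ is a retract of
$\Ext_{E(2)}^{s,t}(M,\F_2)$, with $h_0$ corresponding to~$v_0$.
By Proposition~\ref{tate_prp} and~\ref{low_item}, for $s>0$ the group $E_2^{s,t}$ vanishes if $t-s$ is odd,
and $h_0$ is injective on it in all cases.\\

\noindent
We next show that $h_0$ is injective on $E_2^{0,t}$ as well.
Suppose $f\!:H^*Z\lra\Si^t\F_2$ satisfies $h_0f=0$.
Then $f\circ r$ corresponds to an $E(2)$-homomorphism $M\lra\Si^t\F_2$ annihilated by~$v_0$.
By Proposition~\ref{tate_prp} with $s=0$, this homomorphism lifts to $\Si^tE(2)$.
Inducing the lift up to $A$ and composing with~$j$, we obtain a lift of~$f$,
$$\tilde f\!:H^*Z\lra\Si^tA.$$
If $f\neq0$, then $\tilde f$ is surjective, and $H^*Z$ has a free summand. Thus, $f=0$.\\

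\noindent
We conclude that $h_0$ is injective on the entire $E_2$-term, which is thus concentrated in even values of $t-s$.
The Adams spectral sequence collapses.
Since $Z$ is bounded below and of finite type, every nonzero element $x\in\pi_*Z$ is detected by a nonzero
class $z$ of this spectral sequence. Then $x$ has even degree, and $2^ix$ is detected by $h_0^iz\neq0$ for all~$i$.

\subsection{Proof of Lemma~\ref{trace_lmm}}
\label{trace_subs}

\noindent
The module $A(2)\mm E(2)$ is the double of the subalgebra $A(1)$ generated by $\Sq^1$ and~$\Sq^2$:
the operations $\Sq^2$ and $\Sq^4$ act on $H^*Y$ as $\Sq^1$ and $\Sq^2$ act on $A(1)$ by left multiplication.
In $A(1)$,
$$\Sq^1\neq0,\qquad \Sq^1\Sq^3=0,\qquad \Sq^2\Sq^3\neq0,\qquad \Sq^1\Sq^2\Sq^3\neq0.$$
It follows that
\begin{enumerate}[label=(\alph*)]
\item\label{eta_item} $\Sq^2\!:H^0Y\lra H^2Y$ and $\Sq^2\!:H^{10}Y\lra H^{12}Y$ are nonzero;
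\item\label{nu_item} there is a class $z\in H^6Y$ with $\Sq^2z=0$ and $\Sq^4z\neq0$.
\end{enumerate}
We construct $\tau$ over the skeleta $Y^{(i)}$ of~$Y$.\\

\noindent
By~\ref{eta_item}, $Y^{(2)}=S^0\cup_{\eta}e^2$.
Since $2\eta=0$, twice the unit of $R$ extends to a map $f\!:Y^{(2)}\lra R$.
As $\eta^2\neq0$ and $\eta^3=4\nu$, the group $\pi_3Y^{(2)}$ is~$\Z/4$.
Thus, $4f$ extends over the $4$-cell.
Since $\pi_5R$ and $\pi_7R$ vanish, it extends further to a map
$$g\!:Y^{(8)}\lra R \qquad\hbox{with}\quad g\circ\iota=8.$$

\noindent
Let $a\!:S^9\lra Y^{(8)}$ be the attaching map of the $10$-cell.
By~\ref{eta_item}, the attaching map of the $12$-cell projects to $\eta$ on $Y^{(10)}/Y^{(8)}=S^{10}$.
Therefore, $a\circ\eta=0$. By~\ref{groups_item}, the obstruction $g\circ a\in\pi_9R$ is then either $0$ or~$\nu^3$.\\

\noindent
In the latter case we alter~$g$.
Choose a map $Y^{(6)}\lra S^6$ which pulls back the generator of $H^6S^6$ to the class $z$ of~\ref{nu_item}.
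Since $\Sq^2z=0$, it extends to a map $c\!:Y^{(8)}\lra S^6$.
Since $\Sq^4z\neq0$, the element $c\circ a\in\pi_9S^6$ is an odd multiple of~$\nu$.
Viewing $\nu^2$ as a map $S^6\lra R$, we obtain
$$\big(g+\nu^2\circ c\big)\circ a=\nu^3+\nu^3=0 \qquad\hbox{and}\qquad \big(g+\nu^2\circ c\big)\circ\iota=8.$$
In either case, $8$ times the unit thus extends over $Y^{(10)}$.
Since $\pi_{11}R=0$, it extends to a map $\tau\!:Y\lra R$.\\

\noindent
By~\eqref{stong_e}, the cohomology of $R$ in degrees at most $12$ is spanned by
$U$, $w_8U=\Sq^8U$, and $w_{12}U=\Sq^{12}U$.
As $\tau$ has even degree on the bottom cell, $\tau^*U=0$.
Since $Y$ is $12$-dimensional, it follows that $\tau^*=0$.
This concludes the proof of Lemma~\ref{trace_lmm} and of Theorem~\ref{string_thm}.

\subsection{Proof of Lemma~\ref{compare_lmm}}
\label{compare_subs}

\noindent
Choose $m\ge2$ with $2m\ge k$. Let $T$ be the Thom spectrum of the infinite loop map
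$$\Om^{\infty}\Si^{2m}MU\lra\Om^{\infty}\Si^{2m}ku=BU\lr{2m}\lra BU$$
induced by the standard complex orientation of~$ku$.
It is an $E_{\infty}$-ring with an $E_{\infty}$-map to~$R$.
By~\ref{wilson1_item}, its homology is even and is thus a comodule over the Hopf algebra $P$ of
Subsection~\ref{comod_subs}.
The next lemma is of the type proved in \cite{HR} and~\cite{Ho}, and the finite complex in it is
of the kind constructed by Mitchell~\cite{Mi} and J.~Smith (see Appendix~C in~\cite{Ra}).
We include a proof of the form we need.

\begin{lmm}
\label{even_lmm}
There is a nonzero finite spectrum $W$ with even cells such that $\pi_*(T\wedge W)$ is even.
\end{lmm}

\noindent
{\it Proof:} The Thom class of $T$ induces a homomorphism of comodule algebras $H_*T\lra P$.
Let $B$ be its image and $J$ its kernel. Set $\bar P=P/B^+P$ and $\cS=\Spec\bar P$.
A series $g$ as in~\eqref{series_e} determines a multiplicative operation on even cohomology which sends the
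first Chern class $x$ of a line bundle to~$g(x)$.
The subgroup $\cS$ consists of the operations fixing the Thom class of~$T$.
The product of the complex cobordism Euler classes of the $m$ standard line bundles $L_i$ defines a map
$$(\C\bP^{\infty})^m\lra\Om^{\infty}\Si^{2m}MU.$$
Up to sign and duals, it pulls back the universal bundle to $\prod_i(L_i\!-\!1)$.
Since $\cS$ fixes the Thom class of this virtual bundle, \eqref{cube_e} holds over~$\bar P$.
By Lemma~\ref{finite_lmm}, $\cS$ is a finite infinitesimal group scheme.\\

\noindent
Let $V$ be the reduced homology of $\C\bP^N$ with $N=p^m$.
Since $\bar P$ is generated by $\xi_1,\ldots,\xi_{m-1}$, the action on $V$ embeds $\cS$ into a
Frobenius kernel $\GL(V)_r$. Let $\St_r$ be the Steinberg module of $\GL(V)$ of highest weight
$(p^r\!-\!1)(N\!-\!1,\ldots,1,0)$. It is injective over $\GL(V)_r$, by Section~II.10.2 in~\cite{Ja},
and thus over~$\cS$. It is also an indecomposable tilting module, and its highest weight has distinct parts.
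The summands of the tensor powers of $V$ include all indecomposable tilting modules with
$p$-regular highest weights; see~\cite{Mh}.
Thus, $\St_r$ is a summand of $V^{\otimes d}$ for some~$d$.
By Schur-Weyl duality~\cite{dCP}, it is the image of an idempotent in the group algebra $\F_p[\mathfrak S_d]$.
As $\Q$ is a splitting field for $\mathfrak S_d$, this idempotent lifts to $\Z_{(p)}[\mathfrak S_d]$.
Let $W$ be the corresponding summand of the suspension spectrum of $(\C\bP^N)^{\wedge d}$.
It has even cells, and $H_*W$ is an injective, hence cofree, comodule over the connected Hopf algebra~$\bar P$.\\

\noindent
The powers of $J$ give a filtration of $H_*(T\wedge W)$ by subcomodules, which is finite in each degree.
Its quotients $L_i=(J^i/J^{i+1})\otimes H_*W$ are $B$-modules in $P$-comodules.
Each $\bar L_i$ is the tensor product of a $\bar P$-comodule with $H_*W$ and so is cofree.
By Lemma~\ref{cofree_lmm}, each $L_i$ is a direct sum of even suspensions of~$P$.
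By change of rings, $\Ext_{A_*}(\F_p,P)$ is a polynomial algebra on classes of bidegrees $(1,2p^i\!-\!1)$.
The Adams $E_2$-term of $T\wedge W$ is thus concentrated in even values of $t-s$, which proves the lemma.\\

\noindent
We now deduce Lemma~\ref{compare_lmm}.
After a suspension, we can assume that $W$ has a cell of dimension zero.
A finite spectrum is rationally a wedge of spheres. Thus, there exist $a,b\ge0$ such that
$p^a$ on $S^0$ factors through~$W$, and $p^b$ on the dual spectrum $DW$ factors through a wedge of spheres.\\

\noindent
The groups $\pi_*(T\wedge MU\wedge W)$ are even.
Each homogeneous element of them is adjoint to a map $\Si^{2i}DW\lra T\wedge MU$.
We extend these maps $T$-linearly and take their sum. This gives a cofiber sequence of $T$-modules
$$K\lra F\stackrel{q}{\lra}T\wedge MU\stackrel{\partial}{\lra}\Si K,$$
in which $F$ is a wedge of even suspensions of $T\wedge DW$.
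By construction, $q\wedge W$ is surjective on homotopy groups.
By Lemma~\ref{even_lmm} and because $DW$ has even cells, $\pi_*(F\wedge W)$ is even.
Therefore, so is $\pi_*(K\wedge W)$.\\

\noindent
The $T$-module map $\partial$ is determined by its restriction $MU\lra\Si K$.
The composition
$$MU\lra\Si K\lra\Si K\wedge W$$
is null, because $MU$ has only even cells and the target has only odd homotopy groups.
Thus, $p^a\partial=0$, and $p^a$ on $T\wedge MU$ factors through $F$ in the category of $T$-modules.
We now apply the functor $R\wedge_T(-)$.
It follows that $p^a$ on $R\wedge MU$ factors through a wedge of suspensions of $R\wedge DW$,
and so $p^{a+b}$ factors through a wedge of suspensions of~$R$.
If $p^e$ annihilates the torsion of $\pi_*R$, then $p^{a+b+e}$ annihilates the torsion of $MU_*R$.

\subsection{Proof of Lemma~\ref{ghost_lmm}}
\label{ghost_subs}

\noindent
Let $X=\Om^{\infty}\Si^dBP\lr1$ and $n=d-2p$, so that $n\ge3$.
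Denote by $E$ the Morava $E$-theory of height~$n$.
Suppose $p^e$ annihilates the torsion of $MU_*X$, i.e.~$p^e$ and $p^{e+1}$ have the same kernel.
By the exactness statement in~\ref{morava_item}, $p^e$ then annihilates the torsion of~$E_*X$.
We will see that this is incompatible with the next two lemmas.

\begin{lmm}
\label{nilp_lmm}
Suppose $p^e$ annihilates the torsion of $E_*X$.
If the rationalization of a map $\gamma\!:\Si^{\infty}X_+\lra\Si^NE$ is null, then
$p^{e(n+1)}\gamma^{n+1}=0$ in~$E^*X$.
\end{lmm}

\noindent
{\it Proof:} We call a map of $E$-modules a {\tt ghost} if it is zero on homotopy groups.
If $\pi_*L$ has projective dimension at most~$i$, then every composition of $i\!+\!1$ ghosts starting at $L$
is null. This is the ghost lemma; see~\cite{Ch}.
For $i=0$, it holds because $L$ is a retract of a free module.
For $i>0$, choose a map from a free module to $L$ which is onto on homotopy groups.
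The first ghost factors through its cofiber, whose homotopy has projective dimension at most $i\!-\!1$,
and induction applies.
By~\ref{morava_item}, all graded $E_*$-modules have projective dimension at most~$n$.\\

\noindent
The cap product with $\gamma$ is a map of $E$-modules
$$\kappa\!:E\wedge X_+\lra\Si^NE\wedge X_+.$$
It is rationally null, and so its image on homotopy groups consists of torsion elements.
Thus, $p^e\kappa$ is a ghost and $(p^e\kappa)^{n+1}=0$.
Composing on one side with the unit $\Si^{\infty}X_+\lra E\wedge X_+$ and on the other with the projection
$E\wedge X_+\lra E$, we obtain the claim.

\begin{lmm}
\label{class_lmm}
There is a class $\gamma\in E^*X$ whose rationalization is null and
none of whose powers is a torsion element.
\end{lmm}

\noindent
{\it Proof:} Let $u\in BP\lr1^d(X)$ be the tautological class.
With the notation of~\ref{delta_item}, the class $\delta_{n-1}\cdots\delta_2u$ in the $BP\lr{n\!-\!1}$-cohomology
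of $X$ has degree
$$N=d+\sum_{i=2}^{n-1}(2p^i\!-\!1)=2\big(1+p+\ldots+p^{n-1}\big).$$
The map $\delta_2$ is zero on homotopy groups and so is rationally null.
Thus, the map of spaces $X\lra\Om^{\infty}\Si^NBP\lr{n\!-\!1}$ representing this class is rationally null.
Composing it with the section of~\ref{wilson2_item}, we obtain a rationally null class
$\tilde\gamma\in BP^N(X)$ which lifts $\delta_{n-1}\cdots\delta_2u$. Let $\gamma$ be its image in~$E^NX$.\\

\noindent
Let $V=(\Z/p)^n$ and let $a_1,\ldots,a_n$ be the standard basis of~$H^1(BV)$.
The class $\delta_1\delta_0(a_1\cdots a_n)$ has degree $n+2p=d$ and thus defines a map $\varphi\!:BV\lra X$.
By~\ref{delta_item}, the mod~$p$ reduction of $\varphi^*\tilde\gamma$ is a nonzero multiple of
\begin{equation}\label{moore_e}
Q_{n-1}\cdots Q_1Q_0(a_1\cdots a_n)=\pm\det\big(x_i^{p^j}\big)_{1\le i\le n,\,0\le j\le n-1},
\qquad\hbox{where}\quad x_i=Q_0a_i.
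\end{equation}
This equality holds because $Q_j$ is a derivation with $Q_ja_i=x_i^{p^j}$ and $Q_jx_i=0$.\\

\noindent
By~\ref{BV_item}, $\varphi^*\tilde\gamma$ is represented by a power series in $x_1,\ldots,x_n$ with
coefficients in~$BP^*$. For degree reasons, it has no terms of polynomial degree less than $N/2$, and its terms
of polynomial degree $N/2$ have coefficients in~$\Z_{(p)}$.
Modulo~$p$, these terms add up to a nonzero multiple of~\eqref{moore_e}.
If $\mathfrak m$ is the maximal ideal of~$E_0$, then
$$E^*(BV)/\mathfrak m=(E^*/\mathfrak m)[x_1,\ldots,x_n]\big/\big(x_1^{p^n},\ldots,x_n^{p^n}\big).$$
All exponents in~\eqref{moore_e} are less than~$p^n$. Therefore, $\varphi^*\gamma\neq0$.\\

\noindent
By the Weierstrass preparation theorem, $E^0(BV)$ is a commutative Hopf algebra which is free of finite rank
over~$E_0$. It embeds into its tensor product with the field of fractions of~$E_0$.
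The latter is reduced, as finite group schemes in characteristic zero are \'etale.
Thus, $E^0(BV)$ is torsion-free and has no nonzero nilpotent elements.
Since $E$ is $2$-periodic and $N$ is even, no power of $\varphi^*\gamma$ is a torsion element.
The same then holds for~$\gamma$.\\

\noindent
Lemmas~\ref{nilp_lmm} and~\ref{class_lmm} show that no power of $p$ annihilates the torsion of~$E_*X$.
This concludes the proof of Lemma~\ref{ghost_lmm} and of Theorem~\ref{unbounded_thm}.

\end{document}
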